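\documentclass[a4paper,11pt]{article}
\usepackage[hmargin=2.6cm,vmargin=2.8cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vol}{|\Lambda|}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\lo}{\mathfrak{L}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\hZ}{\widehat{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\x}{\mathrm{x}}
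\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\no}[1]{\mathopen{:}\,#1\,\mathclose{:}}
\newcommand{\tri}[1]{|\!|\!|#1|\!|\!|}

\title{The Carr--Maradudin Expansion for the Ground State Energy\\
of the Electron Gas in the High-Density Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the expansion of the ground state energy of three-dimensional jellium through the term of order $r_s\log r_s$, which Carr and Maradudin obtained formally in 1964. The remainder is $O(r_s)$. The thermodynamic limit is taken first, and the Coulomb potential has no cutoff. The proof regularizes the Fermi surface on the relative energy scale $r_s^{3/2}$, at a cost controlled by a Weyl bound. For the regularized gas we write the Hamiltonian as a sum of squares plus one-body terms by solving a fixed point equation. The matching upper bound comes from a superposition of Slater determinants whose overlaps define a log-concave measure.
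\end{abstract}

\tableofcontents

\section{Introduction}

We study $N$ electrons in a cube $\mathcal C\subset\mathbb R^3$, neutralized by a uniform background of density $\varrho=N/|\mathcal C|$. In atomic units the Hamiltonian is
\begin{equation}\label{eq:jellium}
\sum_{j=1}^N\Big(-\frac12\Delta_{x_j}-\int_{\mathcal C}\frac{\varrho\,dy}{|x_j-y|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}+\frac{\varrho^2}2\int_{\mathcal C^2}\frac{dx\,dy}{|x-y|}\;.
\end{equation}
It acts on $\bigwedge^NL^2(\mathcal C;\mathbb C^2)$, with Dirichlet boundary conditions. Let $r_s=(3/4\pi\varrho)^{1/3}$, and let $\epsilon(r_s)$ be the lower limit of the ground state energy per particle as $N\to\infty$ at fixed $\varrho$. (On the existence of the limit, which we do not need, see \cite{LN}.) Our goal is to show that, as $r_s\to0$,
\begin{equation}\label{eq:CM}
\begin{split}
\epsilon(r_s)={}&\frac3{10\,b^2r_s^2}-\frac3{4\pi b\,r_s}+\frac{1-\log2}{\pi^2}\log r_s+B_0\\
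&+\frac{b\,(7\pi^2-72\log2-6)}{24\pi^3}\;r_s\log r_s+O(r_s)\;,
\end{split}
\end{equation}
where $b=(4/9\pi)^{1/3}$ and $B_0$ is an explicit integral.

The first two terms are the kinetic and exchange energies of the Fermi sea. Higher orders of perturbation theory diverge and have to be resummed. In this way Macke \cite{Ma} found the logarithm, and Gell-Mann and Brueckner \cite{GB} the constant $B_0$; see also \cite{OMS}. The term $r_s\log r_s$ was studied by DuBois \cite{DB} and computed by Carr and Maradudin \cite{CM}. We refer to \cite{LG} for its closed form, and to \cite{MPP} for the present state of the formal series. This is the first term in which screening and exchange act together, so it is not given by the random phase approximation (RPA) plus second-order exchange.

On the rigorous side, Graf and Solovej \cite{GS} proved the first two terms of \eqref{eq:CM}. The RPA has been justified on a fixed torus in the mean-field scaling, for regular potentials in \cite{BNPSS,CHN1}, and for the Coulomb potential in \cite{CHN2,CHN3}. The last two works establish the mean-field analogue of the Gell-Mann--Brueckner formula. In the thermodynamic limit, an RPA upper bound for potentials with smooth, compactly supported Fourier transform was recently obtained in \cite{BLPS}. The subject of this paper is the second line of \eqref{eq:CM}, for which we know of no earlier proof. The terms in the first line are derived along the way.

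One step of our proof parallels an idea used by Fresta, Porta and Schlein \cite{FPS} for the dynamics of extended Fermi gases. A sharp Fermi surface obstructs estimates that are uniform in the volume. One therefore regularizes it on an energy scale too small to be seen at the desired precision, and pays for this with a Weyl bound on the number of states in the corresponding shell. In \cite{FPS} the regularization is a temperature. Here it is a gap $\theta=\alpha^{3/2}$ in the excitation energies, where $\alpha\propto r_s$ is the coupling constant in Fermi units. The Weyl bound gives a cost $\theta^2=\alpha^3$ per unit volume, which is the size of the remainder in \eqref{eq:CM}. In return, the sums over energy denominators that occur in exchange processes grow only like $\log^2\alpha$. The dynamical estimates of \cite{FPS} are not used.

For the lower bound we use the positivity of $\{T^*,T\}$ for operators $T$ that are cubic in the fermionic fields. This device goes back to Bell \cite{Be}; see also \cite{Ch,Ha}. It was used to factorize the RPA Hamiltonian in \cite{CHN3}, the work closest to ours in method. There the factorization leaves quartic error terms, which are estimated in finite volume. We remove the quartic errors altogether: thanks to the gap, the equation for an exact factorization can be solved by a contraction argument, uniformly in the volume.

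For the upper bound we start from the ring coupled-cluster state \cite{Fr}, written as a Gaussian superposition of Slater determinants in Thouless form \cite{Th}. We restrict the superposition to a convex set. The overlaps then define a log-concave probability measure, and the energy can be computed by integration by parts.

The paper is organized as follows. Section \ref{sec:main} fixes the notation and states Theorem \ref{thm:main}. In Section \ref{sec:reg} we introduce the regularized gas and state a lower and an upper bound on a torus. These are proved in Sections \ref{sec:low} and \ref{sec:up}. In Section \ref{sec:proof} we deduce Theorem \ref{thm:main}. Appendix \ref{app:sums} bounds some momentum sums, and Appendix \ref{app:asym} computes the coefficients.

\section{The ground state energy at high density}\label{sec:main}

\subsection{Fock space formalism}

We rescale lengths so that the Fermi momentum is one. The density becomes $n_0=1/3\pi^2$. Up to an overall factor, the kinetic energy becomes $-\Delta$ and all Coulomb terms are multiplied by $\alpha=2b\,r_s$. If $e(\alpha)$ denotes the resulting energy per unit volume, then
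\begin{equation}\label{eq:scale}
\epsilon(r_s)=6\pi^2\alpha^{-2}e(\alpha)\;.
\end{equation}

Most of the proof takes place on a torus $\Lambda$ of side $L$. The letters $k,l$ denote momenta in $(2\pi/L)\mathbb Z^3$. A \emph{mode} $r$ consists of a momentum and a spin; shifts and reflections act on the momentum only. Let $a_r^*,a_r$ be the creation and annihilation operators. Set $e_r=|r|^2-1$ and $B=\{r:e_r\le0\}$, and let $\Omega$ be the Slater determinant filling $B$. Modes in $B$ are called holes, the others particles. Colons denote normal ordering with respect to $\Omega$. We write $n_r=a_r^*a_r$ for particles and $n_r=a_ra_r^*$ for holes. Further,
\[
x_k(r)=a^*_{r-k}a_r\;,\quad \rho_k=\sum_rx_k(r)\;,\quad L_k=L_k^+=\{p\notin B:p-k\in B\}\;,\quad L_k^-=k-L_k\;.
\]
Thus $r$ and $r-k$ lie on opposite sides of the Fermi surface exactly when $r$ belongs to one of the two \emph{lunes} $L_k^\pm$.

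For even coefficients $g_k\ge0$ consider, on $N$-particle states,
\begin{equation}\label{eq:H}
\begin{split}
H[g]&=\sum_r|r|^2a_r^*a_r+\frac12\sum_{k\ne0}g_k(\rho_k^*\rho_k-N)\\
&=E_\Omega[g]+\sum_r(|r|^2-I_g(r))\no{a_r^*a_r}+\frac12\sum_{k\neq0}g_k\no{\rho_k^*\rho_k}\;,
\end{split}
\end{equation}
where $I_g(r)=\sum_{k\ne0}g_k1_B(r-k)$ and $E_\Omega[g]=\sum_{r\in B}|r|^2+\frac12\sum_{k\ne0}g_k(|L_k|-|B|)$. The Coulomb interaction corresponds to $v_k=4\pi\alpha/(\vol|k|^2)$, with $v_0=0$. It is standard that $E_\Omega[v]/\vol\to1/5\pi^2-\alpha/4\pi^3$. The function $I=\lim_{L\to\infty}I_v$ is radial and decreasing. Let $I_F$ be its value on the Fermi surface and set $\sigma_r=|I(r)-I_F|$. Then
\begin{equation}\label{eq:HF}
\sum_r(|r|^2-I(r))\no{a_r^*a_r}=\sum_r(|e_r|+\sigma_r)n_r+(1-I_F)(N-|B|)\;.
\end{equation}
We write $\lesssim$ for bounds with constants independent of $\alpha$ and $L$, and $\br k=1+|k|$. Note that $\sigma_r\lesssim\alpha\min\{1,|e_r|\log(2+1/|e_r|)\}$.

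\subsection{Main result}

For $k,u>0$ define the Lindhard function and its limit at $k=0$,
\begin{equation}\label{eq:Lind}
Q(k,u)=\frac1{2k}\int_{-1}^1\frac{(1-t^2)(t+k/2)}{(t+k/2)^2+u^2}\,dt\;,\qquad R(u)=1-u\arctan\frac1u\;.
\end{equation}
For $k,k'\in\mathbb R^3$, let $\omega(k,k')$ be the volume of the set of $h\in\mathbb R^3$ such that $h$ and $h+k-k'$ lie inside the unit ball, while $h+k$ and $h-k'$ lie outside. Set
\begin{align*}
c_\x&=\frac1{(2\pi)^9}\int\frac{16\pi^2\,\omega(k,k')}{|k|^2|k'|^2\;2k\cdot k'}\,dk\,dk'\;,\\
c_2&=c_\x+\frac1{2\pi^5}\int_0^\infty\Big[R^2\Big(\log\frac{2R}\pi-\frac12\Big)-2\int_0^\infty\big(Q^2-R^2\,1_{k\le1}\big)\frac{dk}k\Big]du\;.
\end{align*}

\begin{theorem}[Carr--Maradudin Expansion]\label{thm:main}
As $\alpha\to0$,
\[
e(\alpha)=\frac1{5\pi^2}-\frac\alpha{4\pi^3}+c_1\alpha^2\log\alpha+c_2\alpha^2+c_3\alpha^3\log\alpha+O(\alpha^3)\;,
\]
where
\[
c_1=\frac{1-\log2}{6\pi^4}\;,\qquad c_3=\frac{\pi^2-6}{288\pi^5}+\frac{\pi^2-12\log2}{48\pi^5}\;.
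\]
\end{theorem}

\begin{remark}
(i) By \eqref{eq:scale}, this is \eqref{eq:CM} with $B_0=6\pi^2(c_2+c_1\log2b)$. The coefficient of $r_s\log r_s$ is approximately $0.00923$.

(ii) The first part of $c_3$ comes from the RPA. The second comes from the exchange correction to the polarization.

(iii) The formal series continues with a term of order $\alpha^3$. We do not identify its coefficient.
\end{remark}

\section{The gas with a regularized Fermi surface}\label{sec:reg}

\subsection{Scales and phase space bounds}

From now on $\alpha$ is small. We set
\[
\kappa=\alpha^{1/2},\quad\theta=\alpha^{3/2},\quad k_0=\alpha^{5/6},\quad k_\infty=\alpha^{-2},\quad\lo=\log(1/\alpha),\quad\bar k=\min\{1,|k|+\theta\}\;,
\]
and $\ell(x)=\theta+\alpha\sqrt{\kappa x}+\alpha x\min\{x,1\}$. Fix a smooth radial function $0\le\vartheta\le1$, supported in the unit ball, with $\vartheta(0)=1$. The regularized interaction is
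\[
g_k=\frac{4\pi\alpha}{\vol}\,\frac{\varphi(k)}{|k|^2+k_0^2\,\vartheta(k/k_0)}\;.
\]
We use two choices of the cutoff $\varphi$ and of the regularized excitation energy $\ve_r$, one for each bound:
\begin{align*}
\text{(L)}\qquad&\varphi(k)=(1+|k|^2/k_\infty^2)^{-1},&&\ve_r=\max\big\{|e_r|+\sigma_r-C_1\ell(|e_r|),\ \tfrac12|e_r|+\theta\big\}\;;\\
\text{(U)}\qquad&\varphi(k)=1_{|k|\le k_\infty},&&\ve_r=|e_r|+\sigma_r+\theta\;.
\end{align*}
The absolute constant $C_1$ is fixed in Section \ref{sec:onebody}. In both cases
\begin{equation}\label{eq:eps}
\tfrac12|e_r|+\theta\le\ve_r\le2|e_r|+2\theta\;,\qquad\big|\ve_r-|e_r|-\sigma_r\big|\lesssim\ell(|e_r|)\;,
\end{equation}
and only the last bound depends on $C_1$. In particular $|\ve_r-|e_r||\lesssim\alpha\lo|e_r|+\theta$. The energy of the pair $(r,r-k)$ is $\lambda_k(r)=\ve_r+\ve_{r-k}$.

We always assume $L\ge\alpha^{-n_*}$, with $n_*$ a large absolute constant. Apart from the integrable singularity of $v$, our summands are piecewise H\"older continuous, with bounds and integrable envelopes that are polynomial in $1/\alpha$. Hence normalized momentum sums may be replaced by integrals, with errors $O(\alpha^{100})$. We do so without further comment.

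\begin{lemma}[Phase Space Bounds]\label{lem:ps}
For $\theta\le x\le1$ we have the Weyl bound $\#\{r:|e_r|\le x\}\lesssim x\vol$. Moreover,
\begin{gather}
|L_k|\lesssim\bar k\vol\;,\qquad\sum_{p\in L_k}\frac1{\lambda_k(p)}\lesssim\frac\vol{\br k^2}\;,\qquad\sup_p\sum_{q\in L_k^\pm}v_{p-q}\lesssim\alpha\bar k\log\frac2{\bar k}\;,\label{eq:lune}\\
\sum_i\frac{g_{i-m}}{\ve_i}\lesssim\frac{\alpha\lo^2}{\br m}\;.\label{eq:gap}
\end{gather}
Finally, let $\tau_{ij}=g_{i-j}/(\ve_i+\ve_j)$ if exactly one of $i,j$ is a hole, and $\tau_{ij}=0$ otherwise. Then
\begin{equation}\label{eq:mi}
\mu_i:=\sum_j\tau_{ij}\lesssim\frac{\alpha\log^2(2+1/\ve_i)}{\br i^4}\;,\qquad\sum_i\mu_i^q\le C_q\,\alpha^q\vol\quad(q\ge1)\;.
\end{equation}
\end{lemma}

\begin{proof}
The Weyl bound is the volume of a shell. In bipolar coordinates, after integration over the azimuth, $dr=(\pi/2|k|)\,de_r\,de_{r-k}$. Hence
\begin{equation}\label{eq:bip}
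\big|\{r\in\mathbb R^3:|e_r|+|e_{r-k}|\le x\}\big|\lesssim x^2/|k|\;.
\end{equation}
Each lune lies in a ball of radius one, and within distance $|k|$ of the Fermi surface. On it, $|e_r|+|e_{r-k}|$ differs from $|k|^2$ by at most $2|k|$. This gives the first two bounds in \eqref{eq:lune}. For the other bounds we first integrate over spheres, using
\[
\int_{|q|=t}\frac{dS(q)}{(|p-q|+d)^2}\lesssim\log\Big(2+\frac1{d+||p|-t|}\Big)\qquad(t\le3)\;,
\]
with $d=k_0$ in \eqref{eq:gap} and $d=0$ otherwise. The radial integral of the energy denominator gives one more logarithm. For large momenta we use $\ve_i\gtrsim|i|^2$.
\end{proof}

\subsection{The RPA kernels}

The following matrices are variants of those in \cite{CHN1,CHN3}. Fix $k$ and drop it from the notation. On $\ell^2(L_k)$, let $\lambda$ be multiplication by $\lambda_p=\lambda_k(p)$, and let $\one$ be the constant function. Define
\begin{gather*}
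\G=g\one\one^T,\qquad\V=v\one\one^T,\qquad\Pi(s)=\sum_{p\in L_k}\frac{2\lambda_p}{\lambda_p^2+s^2}\;,\qquad E=\big(\lambda^2+2\lambda^{1/2}\G\lambda^{1/2}\big)^{1/2},\\
1+2A=\lambda^{-1/2}E\lambda^{-1/2},\qquad\tA=\frac A{1+2A}\;,\qquad t=\frac A{1+A}\;,\qquad y=g\lambda^{-1/2}E^{-1}\lambda^{1/2}\one\;,\\
\fp=\frac{A+\tA}2=\frac t{1-t^2}\;,\qquad\fn=\frac{A-\tA}2=A\tA=\frac{t^2}{1-t^2}\;,\qquad w=\frac{g/2}{1+g\Pi(0)}\;.
\end{gather*}
Operator monotonicity of the square root gives $1\le1+2A\le(1+g\Pi(0))^{1/2}$. From the definitions and the rank-one formula for $E^{-2}$,
\begin{equation}\label{eq:ric}
\begin{gathered}
(1+2A)\lambda(1+2A)=\lambda+2\G\;,\qquad(1+2A)\lambda y=g\one\;,\\
y^T\lambda y=g/2-w\;,\qquad(1+2A)^{-1}y=2w\lambda^{-1}\one\;.
\end{gathered}
\end{equation}
Write $\Delta C=\lambda C+C\lambda$. We multiply the first identity on both sides by $1-t$, by $1-2\tA$ and by $\tA$. The first product gives the first formula below, and the other two give the second:
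\begin{equation}\label{eq:ric2}
\Delta t=(1-t)\G(1-t)\;,\qquad\Delta\fp=\G-\tA\G-\G\tA\;.
\end{equation}
Inserting the rank-one formula for $(E^2+s^2)^{-1}$ in the integral representations of $E^{\pm1}$, we find
\begin{equation}\label{eq:int}
\begin{gathered}
\big(A(p,q),\ \tA(p,q)\big)=\frac{2g}\pi\int_0^\infty\frac{(s^2,\ \lambda_p\lambda_q)}{(\lambda_p^2+s^2)(\lambda_q^2+s^2)}\,\frac{ds}{1+g\Pi(s)}\;,\\
y(p)=\frac{2g}\pi\int_0^\infty\frac1{\lambda_p^2+s^2}\,\frac{ds}{1+g\Pi(s)}\;.
\end{gathered}
\end{equation}
Let $A^{(1)}(p,q)=g/(\lambda_p+\lambda_q)$ and $\zeta_k=\min\{1,\alpha|k|^{-2}\br k^{-2}\}$. Then, entry by entry,
\begin{equation}\label{eq:ptw}
0\le A,\tA\le A^{(1)},\qquad A^{(1)}-A,\ A^{(1)}-\tA\lesssim\zeta_kA^{(1)},\qquad0\le y\le g/\lambda\;,\qquad\tA\one\lesssim\zeta_k\;.
\end{equation}
For the last bound we also used $2\tA\one=\one-\lambda y/g\le\one$. With \eqref{eq:lune} it follows that
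\begin{equation}\label{eq:norms}
\begin{gathered}
\|A_k\|\lesssim\min\Big\{\frac\kappa{|k|+k_0},\frac\alpha{|k|^2\br k^2}\Big\}\le\alpha^{-1/3},\qquad\|\G_k\|\lesssim\alpha^{1/6},\\
\|A_k\|_{\rm HS}\lesssim b_k:=\min\Big\{\frac{\kappa^{3/2}}{|k|^{3/2}},\frac\alpha{|k|^2\br k^2}\Big\}\;,\qquad\sum_k\ell(|k|\br k)\tr\fn_k\lesssim\alpha^3\vol\;.
\end{gathered}
\end{equation}
A trace without the index $k$ includes the sum over $k$. Let $f(x)=x-\log(1+x)$. Each of the following three expressions equals $\frac12\tr(E-\lambda-\G)$, by \eqref{eq:ric}--\eqref{eq:int}:
\begin{equation}\label{eq:ring}
E_{\rm ring}:=-\tr A\lambda A=-\frac12\tr t\G=-\frac1{2\pi}\sum_k\int_0^\infty f(g_k\Pi_k(s))\,ds\;.
\end{equation}

To describe exchange terms, we read a family $C_k(p,q)$ as a function $C(ph;p'h')$ of two particle--hole pairs, with $h=p-k$, $p'=-q$ and $h'=k-q$. The \emph{crossed} kernel is $C^\x(ph;p'h')=C(ph';p'h)$ if all four spins agree, and zero otherwise. We put $\br{C,C'}_\x=\sum C\,C'^\x$, summed over all $k,p,q$. Finally, $M_k(p,q)=-v_{p-q}$ if $p,q\in L_k$ have equal spins, and $M_k(p,q)=0$ otherwise. By \eqref{eq:lune} and the Schur test,
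\begin{equation}\label{eq:M}
\|M_k\|+\|\V_k^\x\|\lesssim\alpha\bar k\log(2/\bar k)\;.
\end{equation}

\subsection{Energy bounds on the torus}

For either choice (L) or (U), define
\begin{equation}\label{eq:E}
\cE=E_{\rm ring}+\tfrac12\br{\G,A^{(1)}}_\x+\br{\V,\fp-A^{(1)}}_\x+\tr M\fn\;,\qquad\cI=\frac12\sum_{|k|\le k_0}(v_k-g_k)|L_k|\;.
\end{equation}

\begin{theorem}[Lower Bound]\label{thm:low}
Make the choice (L), and let $N=|B|+o(\vol)$ as $L\to\infty$. Then, for $L$ large enough, $H[g]\ge E_\Omega[g]+\cE-C\alpha^3\vol$ on $N$-particle states.
\end{theorem}

\begin{theorem}[Upper Bound]\label{thm:up}
Make the choice (U), and let $L=\alpha^{-n_*}$. There is a translation invariant state with $|B|$ particles, all with momenta at most $k_\infty+1$, in which
\[
\br{H[v]}\le E_\Omega[v]+\cE-\cI+C\alpha^3\vol\;,\qquad\sup_{k\ne0}\br{\rho_k^*\rho_k}\le C\vol\;.
\]
\end{theorem}

\begin{proposition}[Asymptotics of the Correlation Energy]\label{prop:asym}
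For both choices,
\[
(\cE-\cI)/\vol=c_1\alpha^2\log\alpha+c_2\alpha^2+c_3\alpha^3\log\alpha+O(\alpha^3)\;.
\]
\end{proposition}

The proof of the proposition is postponed to Appendix \ref{app:asym}.

\section{Proof of Theorem \ref{thm:low}}\label{sec:low}

\subsection{A family of operator inequalities}

Let $\varpi_k(r)=\br k/(\br k+|r|)$. Let $\mathcal Y_k$ be the Banach space of real functions of a mode with norm
\[
|F(\infty)|+\sup_r\frac{|F(r)-F(\infty)|}{\varpi_k(r)}\;.
\]
For a kernel $W_k(r,r')$, let $\|W_k\|_*$ be the same norm of the $\mathcal Y_k$-valued function $r\mapsto W_k(r,\cdot)$. Transposition is bounded in this norm. Let $\mathcal K$ be the space of families $W=(W_k)$, with $k=0$ included, such that $\tri W=\sup_k\|W_k\|_*/g_k<\infty$. Let $\mathcal K_0$ be the closed subspace where $W_k(\infty,\cdot)=0$. We set
\[
\Q(W)=\sum_{k,r,r'}W_k(r,r')\no{x_k(r)^*x_k(r')}\;,
\]
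so that $\Q(W)^*=\Q(W^T)$. Identities are meant as quadratic forms on finite linear combinations of plane wave Slater determinants. These vectors form a core, and on them all sums below converge absolutely.

For $\Gamma\in\mathcal K_0$ define
\[
T_i=\sum_{k,r}\Gamma_k(i,r)\no{a^*_{r-k}a_ra_{i-k}}\;.
\]
For a particle $i$ consider $\ve_i(|a_i+T_i/\ve_i|^2+|T_i^*/\ve_i|^2)$, where $|X|^2=X^*X$. For a hole $i$ consider $\ve_i(|a_i^*-T_i^*/\ve_i|^2+|T_i/\ve_i|^2)$. Summing these non-negative operators, we get
\begin{equation}\label{eq:sos}
\sum_i\ve_in_i+2\Re\Q(\Gamma)+\sum_i\ve_i^{-1}\{T_i^*,T_i\}\ge0\;.
\end{equation}

\begin{lemma}[The Anticommutator]\label{lem:anti}
We have
\begin{equation}\label{eq:anti}
\sum_i\ve_i^{-1}\{T_i^*,T_i\}=\Q(\Gamma^T\ve^{-1}\Gamma)+\Re\Q(F(\Gamma))+\sum_mq_m(\Gamma)\,n_m+c(\Gamma)\;,
\end{equation}
with real numbers $q_m(\Gamma)$, with $c(\Gamma)=\sum_i\ve_i^{-1}(\|T_i\Omega\|^2+\|T_i^*\Omega\|^2)$, and with $F=F^{(1)}-2F^{(2)}$, where
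\begin{align*}
F^{(1)}_k(m,r)&=\sum_l\ve_i^{-1}\big[\Gamma_l(i,r-k)\Gamma_{l+k}(i,r)-\Gamma_l(i,r+l)\Gamma_{l+k}(i,r+l)\big]\;,\\
F^{(2)}_k(m,r)&=\sum_l\ve_i^{-1}\,\Gamma_l(i,i-k)\,\Gamma_k(i,r)\;,\qquad\qquad i=m+l\;.
\end{align*}
As bilinear maps $\mathcal K_0\times\mathcal K_0\to\mathcal K$, the expressions $F(\Gamma)$ and $\Gamma^T\ve^{-1}\Gamma$ have norms $O(\alpha\lo^2)$ and $O(\alpha^{-2/3}\lo)$, respectively.
\end{lemma}

\begin{proof}
We apply Wick's theorem. The terms without contractions cancel, since $T_i$ is odd. Double contractions give a quadratic operator, which is diagonal by conservation of momentum and spin. Triple contractions give $c(\Gamma)$. Single contractions give $\sum_j\no{|U_{ij}|^2}+\sum_s\no{|U'_{is}|^2}$, where $U_{ij}$ and $U'_{is}$ are the coefficients of $a_j$ and of $a_s^*$ in $T_i$:
\[
U_{ij}=\sum_{k,r}\delta_{j,i-k}\Gamma_k(i,r)x_k(r)-\sum_l\Gamma_l(i,j)a^*_{j-l}a_{i-l}\;,\qquad U'_{is}=\sum_l\Gamma_l(i,s+l)a_{s+l}a_{i-l}\;.
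\]
The square of the first part of $U_{ij}$ gives $\Gamma^T\ve^{-1}\Gamma$, and the mixed term gives $-2F^{(2)}$. The square of $U'_{is}$ and the square of the second part of $U_{ij}$ give the two terms of $F^{(1)}$.

The bound for $\Gamma^T\ve^{-1}\Gamma$ follows from
\begin{equation}\label{eq:varpi}
\sum_i\ve_i^{-1}\varpi_k(i)^2\lesssim\br k\lo\vol\;,\qquad g_k\br k\vol\lesssim\alpha^{-2/3}\;.
\end{equation}
The bound for $F^{(2)}$ follows from \eqref{eq:gap}, because $\br m^{-1}\le\varpi_k(m)$. In $F^{(1)}$, the limits of the two products at $r=\infty$ cancel. For kernels of norm one, the bracket is therefore at most
\[
Cg_lg_{l+k}\,(1+|l|/\br k)\,\varpi_k(r)\lesssim g_k(g_l+g_{l+k})\,\varpi_k(r)\;.
\]
Here we used $\max\{|l|,|l+k|\}\ge|k|/2$ and the decay of $g$. We conclude by \eqref{eq:gap}, since also $\br{m-k}^{-1}\lesssim\varpi_k(m)$.
\end{proof}

\subsection{Exact factorization}

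We first solve the problem without $F$. Let $s_k=4|k|^2+4\min\{|k|^2/\kappa,1\}$. We split the modes outside $L_k^\pm$ into the \emph{shell} $\cS_k$, where $|e_r|+|e_{r-k}|<s_k$, and the \emph{outer set} $\cO_k$. Put
\[
D_k=\sum_{r\in\cS_k}x_k(r)\;,\quad O_k=\sum_{r\in\cO_k}\no{x_k(r)}\;,\quad S_k=\sum_{r\in\cS_k}\frac1{\lambda_k(r)}\;,\quad w_k'=\frac{g_k/2}{1+g_k(\Pi_k(0)+S_k)}\;.
\]
By \eqref{eq:bip} and the Weyl bound, $S_k\lesssim\vol\log(2+|k|/\kappa)$ for $|k|\le1$. For $|k|\ge1$ we have $S_k\lesssim\vol|k|$. Therefore
\begin{equation}\label{eq:eta}
\begin{gathered}
\eta_k:=\min\{1,g_k(\Pi_k(0)+S_k)\}\lesssim(1+|k|/\kappa)^{-1},\\
\sum_kg_k\eta_k\lesssim\theta\;,\qquad w_k'\gtrsim\alpha^{2/3}\lo^{-1}g_k\;.
\end{gathered}
\end{equation}
Since $|e_{r\pm k}|\le2|e_r|+2|k|+2|k|^2$, a mode $r$ that belongs to an outer pair of momentum $|k|\ge\kappa$ satisfies $3|e_r|\ge|k|^2+2\min\{|k|^2/\kappa,1\}$. Hence
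\begin{equation}\label{eq:outer}
r\in\cO_k\ \text{ or }\ r+k\in\cO_k\qquad\Longrightarrow\qquad\alpha|k|\lesssim\ell(|e_r|)\;.
\end{equation}

Let $\beta_k(r)$ be equal to $\beta'=2w/(1+\sqrt{1+2Sw})$ on $\cS_k$, to $\beta''=2w/\sqrt{1+2Sw}$ on $\cO_k$, and to zero on the lunes. We identify $L_k^-$ with $L_k$ by $r\mapsto k-r$, and define
\[
\Xi_k(i,r)=\begin{cases}A_k(i,r)&i,r\in L_k^+\cup L_k^-\;,\\ y_k(i)&i\in L_k^+\cup L_k^-,\ r\in\cS_k\cup\cO_k\;,\\ \beta_k(r)/\lambda_k(i)&i\in\cS_k\;,\\0&i\in\cO_k\;,\end{cases}\qquad\Gamma^0_k(i,r)=\ve_i\,\Xi_k(i,r)\;.
\]
Then $0\le\Xi_k(i,r)\le g_k/\lambda_k(i)$. The lunes and the shell lie in $\{|r|\lesssim\br k\}$, so $\Gamma^0\in\mathcal K_0$ and $\tri{\Gamma^0}\lesssim1$.

The map $(k,i,r)\mapsto(-k,i-k,r-k)$ preserves $\Xi$ and sends $x_k(r)$ to its adjoint. Averaging over it replaces $\ve_i$ by $\lambda_k(i)/2$, and we obtain
\begin{equation}\label{eq:fact0}
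\begin{split}
2\Re\Q(\Gamma^0)+\Q\big((\Gamma^0)^T\ve^{-1}\Gamma^0\big)&=\Re\Q\big(\lambda\Xi+\tfrac12\Xi^T\lambda\Xi\big)\\
&=\sum_k\Big(\frac{g_k}2\no{\rho_k^*\rho_k}-w'_k\no{O_k^*O_k}\Big)\;.
\end{split}
\end{equation}
Indeed, by \eqref{eq:ric}, the rows in the lunes contribute $\frac g2\no{|\rho|^2}-w\no{|D+O|^2}$. The rows in the shell contribute
\[
\Re\no{D^*(\beta'D+\beta''O)}+\tfrac S2\no{|\beta'D+\beta''O|^2}=w\no{|D+O|^2}-w'\no{|O|^2}\;.
\]
The same computation holds for the matrices: $\lambda\Xi+\Xi^T\lambda+\Xi^T\lambda\Xi=g\one\one^T-2w'1_\cO1_\cO^T$. Since $\Xi\ge0$, the diagonal of $\Xi^T\lambda\Xi$ is at most $g$. Together with $\Xi\le g/\lambda$, this gives
\begin{equation}\label{eq:diag}
\sup_r\sum_i\ve_i^{-1}\Gamma_k^0(i,r)^2\le g_k\eta_k\;.
\end{equation}

Let $\widetilde{\mathbf A}_k$ be the matrix on $L_k^+\cup L_k^-$ whose four blocks all equal $\tA_k$.

\begin{proposition}[Exact Factorization]\label{prop:fix}
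There are $\Gamma=\Gamma^0+\Gamma^1\in\mathcal K_0$ and numbers $0\le w_k''\le g_k$ such that $\tri{\Gamma^1}\lesssim\alpha\lo^2$ and
\begin{equation}\label{eq:fact}
2\Re\Q(\Gamma)+\Q(\Gamma^T\ve^{-1}\Gamma)+\Re\Q(F(\Gamma))=\sum_k\Big(\frac{g_k}2\no{\rho_k^*\rho_k}-w''_k\no{O_k^*O_k}\Big)\;.
\end{equation}
When both indices lie in the lunes,
\begin{equation}\label{eq:G1}
\Gamma_k^1=-\tfrac12(1-\widetilde{\mathbf A}_k)F_k(\Gamma^0)+O(\alpha^{4/3}\lo^5g_k)\qquad\text{entry by entry.}
\end{equation}
\end{proposition}

\begin{proof}
We first construct linear maps $\mathsf L:\mathcal Y_k\to\mathcal Y_k$ and $\mathsf c:\mathcal Y_k\to\mathbb R$, of norm $O(1)$, with
\[
F=(1+\Xi_k^T)\,\mathsf LF+(\mathsf cF)\,1_{\cO_k}\;,\qquad(\mathsf LF)(\infty)=0\;.
\]
This system is triangular. On the lunes it gives $\mathsf LF=(1-\widetilde{\mathbf A})F$, which is bounded by \eqref{eq:ptw}. Let $z=\sum_{L^\pm}y\,\mathsf LF$. By the last identity in \eqref{eq:ric}, $z=2w\sum_{L^\pm}F/\lambda$, so $|z|\le\|F\|_\infty$. Let $z'=(1+\beta'S)^{-1}\sum_{\cS}(F-z)/\lambda$. Both $\beta'|z'|$ and $\beta''|z'|$ are at most $2\|F\|_\infty$. We take $\mathsf LF=F-z-\beta'z'$ on $\cS$, $\mathsf LF=F-F(\infty)$ on $\cO$, and $\mathsf cF=F(\infty)-z-\beta''z'$.

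Given $W\in\mathcal K$, we apply this decomposition in the first variable. We then transpose the part proportional to $1_\cO$ and decompose again. This gives
\[
\Re\Q(W)=\Re\Q\big((1+\Xi^T)\mathcal TW\big)+\sum_k\big((\mathsf c\otimes\mathsf c)W_k\big)\no{O_k^*O_k}\;,
\]
where $\mathcal TW=(\mathsf L\otimes1)W+\big(\mathsf L(\mathsf c\otimes1)W\big)\otimes1_\cO$ defines a map $\mathcal K\to\mathcal K_0$ of norm $O(1)$. In view of \eqref{eq:fact0}, equation \eqref{eq:fact} holds with $w''=w'-(\mathsf c\otimes\mathsf c)W$, provided that
\[
\Gamma^1=-\tfrac12\mathcal TW\;,\qquad W=F(\Gamma^0+\Gamma^1)+(\Gamma^1)^T\ve^{-1}\Gamma^1\;.
\]
By Lemma \ref{lem:anti}, the right side maps a ball of radius $C\alpha\lo^2$ in $\mathcal K_0$ into itself, with Lipschitz constant $O(\alpha^{1/3}\lo^3)$. So there is a solution, and $\tri{W-F(\Gamma^0)}\lesssim\alpha^{4/3}\lo^5$. This proves \eqref{eq:G1}. Finally $|w''-w'|\lesssim\alpha\lo^2g$, which is smaller than $w'$ by \eqref{eq:eta}.
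\end{proof}

\subsection{The one-body terms}\label{sec:onebody}

We claim that $|q_m(\Gamma)|\lesssim\theta$. Denote the three legs of $T_i$ by $s=r-k$, $r$ and $j=i-k$. A double contraction vanishes unless the two contracted legs both create, or both annihilate, excitations of $\Omega$. We distinguish cases according to the legs left uncontracted in $T_i$ and $T_i^*$.

If these are $(s,s)$ or $(r,r)$, the Cauchy--Schwarz inequality gives the bound $C\sum_k\sup_r\sum_i\ve_i^{-1}\Gamma_k(i,r)^2$. By \eqref{eq:diag}, \eqref{eq:eta} and \eqref{eq:varpi}, this is $O(\theta+\alpha^4\lo^5/k_0)=O(\theta)$.

If they are $(j,j)$, the coefficient is $\pm\sum_k\ve_{m+k}^{-1}\big(\sum_{r\in L_k^+}-\sum_{r\in L_k^-}\big)\Gamma_k(m+k,r)^2$. It vanishes for $\Gamma^0$. By \eqref{eq:gap} and $g_k|L_k|\lesssim\alpha^{1/6}$, it is $O(\alpha^2)$ for $\Gamma$.

If they are $(r,j)$ or $(j,r)$, we get at most $C\sum_i\ve_i^{-1}g_{i-m}\sum_sg_{m-s}$. One of the contracted modes is a hole, so $s$ ranges over two balls of radius one. The sum is thus $O(\alpha^2\lo^2)$. This proves the claim.

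Next, $O_k^*O_k-\no{O_k^*O_k}$ is a sum of operators $n_r$, one for each outer pair. Hence \eqref{eq:outer} gives
\[
\sum_kw_k''\no{O_k^*O_k}\ge-C\sum_r\ell(|e_r|)\,n_r\;.
\]
Moreover $|I_g-I|\lesssim\alpha k_0\le\theta$, and $g_0\no{\rho_0^2}=g_0\big((N-|B|)^2-\sum_rn_r\big)=o(\vol)$. Combining \eqref{eq:H}, \eqref{eq:HF}, \eqref{eq:sos}, \eqref{eq:anti} and \eqref{eq:fact}, we arrive at
\[
H[g]\ge E_\Omega[g]-c(\Gamma)+\sum_r\big(|e_r|+\sigma_r-C_0\ell(|e_r|)-\ve_r\big)n_r-o(\vol)\;.
\]
So far we have used only the first bound in \eqref{eq:eps}. Thus $C_0$ does not depend on $C_1$, and we choose $C_1=C_0$. The coefficient of $n_r$ then vanishes unless $|e_r|\lesssim\theta$, in which case it is $O(\theta)$. By the Weyl bound,
\begin{equation}\label{eq:lowc}
H[g]\ge E_\Omega[g]-c(\Gamma)-C\theta^2\vol\;.
\end{equation}

\subsection{The constant}

It remains to show that $-c(\Gamma)\ge\cE-C\alpha^3\vol$. For $\Gamma^0$, only entries with both indices in the lunes contribute to $T_i\Omega$ and $T_i^*\Omega$. Computing the norms, we get
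\[
c(\Gamma^0)=\tr A\lambda A-\br{\lambda A,A}_\x\;.
\]
The part of $c(\Gamma)$ linear in $\Gamma^1$ is $2\tr(A-A^\x)(\Gamma^{1,+-}+\Gamma^{1,-+})$, where the signs label the blocks of $L_k^+\cup L_k^-$. By \eqref{eq:varpi}, the quadratic part is $O(\alpha^4\lo^6\vol)$. We insert \eqref{eq:G1}. Its error term is negligible, because $\sum_kg_k\one^T(A+A^\x)\one\lesssim\alpha^2\lo\vol$ by \eqref{eq:lune} and Lemma \ref{lem:ex}. With $F=F(\Gamma^0)$ we obtain
\begin{equation}\label{eq:const}
\begin{split}
-c(\Gamma)={}&E_{\rm ring}+\br{\lambda A,A}_\x+\tr\big[\fp(F^{+-}+F^{-+})-\fn(F^{++}+F^{--})\big]\\
&-\tr A^\x(F^{+-}+F^{-+})+\sum_{\pm,\pm}\tr A^\x\tA F^{\pm\pm}+O(\alpha^3\vol)\;.
\end{split}
\end{equation}
The sum over the four blocks is at most $C\alpha\lo^2\sum_kg_k\zeta_k\one^TA_k^\x\one\lesssim\alpha^4\lo^3\vol$, by Lemma \ref{lem:ex}. We now evaluate the trace in the first line.

\paragraph{Contribution of $F^{(2)}$.}
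On the lunes, $F^{(2),ab}=(N^{a+}+N^{a-})A$, where $N(m,i)=\Gamma^0_{i-m}(i,i-k)$ for equal spins and $N(m,i)=0$ otherwise. Since $A(\fp-\fn)=\fn$, the term $-2F^{(2)}$ contributes $-2\sum_{a,b}\tr\fn N^{ab}$.

In the off-diagonal blocks $N=\ve_iA^\x$, where $i$ is the hole of its pair in one block and the particle in the other. So $N^{+-}+N^{-+}=A^\x\lambda$. Together with $\br{\lambda A,A}_\x$, these blocks give
\[
\br{\lambda(A-2\fn),A}_\x=\tfrac12\br{\Delta\tA,A}_\x\;.
\]
By Lemma \ref{lem:ex}, this is the sum of the second and third terms of $\cE$, up to $O(\alpha^3\vol)$.

In the diagonal blocks, the pairs $P=(i,m)$ and $P'=(i-k,m-k)$ both have momentum $l=i-m$, and neither lies in a lune. There $N=\frac{\ve_i}{\ve_i+\ve_m}1_{\cS}(P)\beta(P')$. Since $\fn$ is symmetric, the fraction may be replaced by $1/2$. These blocks therefore give $\tr\widehat M\fn$, where $\widehat M$ is $M$ with $v_l$ replaced by
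\[
\hat g(P,P')=1_\cS(P)\beta(P')+1_\cS(P')\beta(P)\;.
\]
Both $2\beta'$ and $\beta''$ lie between $2w'$ and $g$. Hence
\begin{equation}\label{eq:ghat}
0\le g_l-\hat g(P,P')\le g_l\eta_l+g_l1_\cO(P)1_\cO(P')\;.
\end{equation}
By \eqref{eq:eta}, \eqref{eq:outer} and the Schur test, $\|M_k-\widehat M_k\|\lesssim\ell(|k|\br k)$. So $\tr\widehat M\fn=\tr M\fn+O(\alpha^3\vol)$ by \eqref{eq:norms}.

\paragraph{Contribution of $F^{(1)}$.}
Let $m,r$ lie in the lunes. Exactly one of the pairs $(i,m)$ and $(i,m-k)$ is then a particle--hole pair. Rows in the shell vanish on columns in the lunes. So each non-zero product in $F^{(1)}$ consists of one factor $\beta$ and one entry of some $A_{k'}$. For example, if $m=p$, $r=h'$ and $i=p+l$ is a particle, the summand is
\[
\frac{\ve_i}{\ve_i+\ve_p}1_{\cS_l}(i)\big[\beta_l(p')\,A(p+l,h;p'-l,h')-\beta_l(h'+l)\,A(p+l,h;p',h'+l)\big]\;.
\]
In general one leg of each pair is moved without crossing the Fermi surface, and each moved hole brings a minus sign.

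Define $J_{kk'}:\ell^2(L_{k'})\to\ell^2(L_k)$ by $J_{kk'}(p,\tilde p)=\delta_{p-k,\tilde p-k'}-\delta_{p,\tilde p}$, a difference of two partial isometries. We write $\fp=A-\fn$. The terms containing $\fn$ are bounded by $C\sum_{k,k'}v_{k-k'}\zeta_kb_kb_{k'}$. In the terms containing $A$ twice, we symmetrize between the two kernels and between the two pairs. This replaces the factor multiplying them by $\hat g/4$, in each of the two blocks. With $g$ in place of $\hat g$, the result is
\[
\frac12\sum_{k\ne k'}g_{k-k'}\tr A_kJ_{kk'}A_{k'}J_{kk'}^T\ge0\;.
\]
The terms containing $\fn$, and the error due to \eqref{eq:ghat}, are $O(\alpha^3\vol)$ by Lemma \ref{lem:ladder}(i).

\paragraph{Conclusion.}
By the above descriptions of $F^{(1)}$ and $F^{(2)}$, and since $\lambda_pA(p,q)\le g$, the term $\tr A^\x(F^{+-}+F^{-+})$ in \eqref{eq:const} is dominated by the sums in Lemma \ref{lem:loop}. It is therefore $O(\alpha^3\vol)$. Thus $-c(\Gamma)\ge\cE-C\alpha^3\vol$, and Theorem \ref{thm:low} follows from \eqref{eq:lowc}. \qed

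\section{Proof of Theorem \ref{thm:up}}\label{sec:up}

\subsection{The trial state}

Let $\mathcal Z$ be the space of spin-diagonal matrices $Z(p,h)$, from holes to particles with $|p|\le k_\infty+1$, such that $Z(-p,-h)=\overline{Z(p,h)}$. These are real operators in position space, so $\br{Z,Z'}=\tr Z^*Z'$ is a real scalar product. The matrices of Section \ref{sec:reg} act on $\mathcal Z$ through the components $Z_k(p)=Z(p,p-k)$. We write $\|\cdot\|_q$ for Schatten norms.

Let $\gamma_t$ be the centered Gaussian measure on $\mathcal Z$ with covariance $t$. Let $\chi(Z)=\min\{1,(2-\alpha^{-1/3}\|Z\|_\infty)_+\}$; this function is even and log-concave. The trial state is
\[
\Psi=\int\chi(Z)\,\Theta(Z)\,\gamma_t(dZ)\;,\qquad\Theta(Z)=\exp\Big(i\sum_{p,h}Z(p,h)a_p^*a_h\Big)\Omega\;.
\]
It is translation invariant and has $|B|$ particles. Each $\Theta(Z)$ is a Slater determinant, and $\br{\Theta(Z'),\Theta(Z)}=\det(1+Z'^*Z)$. On the support of the cutoffs this determinant is positive, because $Z'^*Z$ is real and small. Let $\E$ be the expectation in the probability measure
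\[
\nu(dZ,dZ')=\|\Psi\|^{-2}\chi(Z)\chi(Z')\det(1+Z'^*Z)\,\gamma_t(dZ)\gamma_t(dZ')\;.
\]
It is even, and symmetric in $Z$ and $Z'$. We put
\[
G=(1+Z'^*Z)^{-1},\quad\hZ=ZG=Z-W\;,\quad\hZ'=Z'G^*=Z'-W'\;,\quad Y=Z\hZ'^*-\hZ'^*Z\;.
\]
The gradients of $\log\det(1+Z'^*Z)$ in $Z$ and $Z'$ are $\hZ'$ and $\hZ$, respectively.

\subsection{Moment bounds and integration by parts}

We use three known inequalities. Let $\gamma$ be a centered Gaussian measure in finite dimensions, with covariance $\Sigma$. Let $\nu$ be a probability measure with an even, log-concave density with respect to $\gamma$. Then $\operatorname{Var}_\nu F\le\int\br{\nabla F,\Sigma\nabla F}\,d\nu$ (Brascamp--Lieb \cite{BL}), and $\int F\,d\nu\le\int F\,d\gamma$ for convex $F$ (Harg\'e \cite{Hg}). Moreover, for a centered Gaussian matrix $X$ and $q\ge2$, the non-commutative Khintchine inequality \cite{LP} states that
\[
\E\|X\|_q^q\le C_q\big(\tr(\E XX^*)^{q/2}+\tr(\E X^*X)^{q/2}\big)\;.
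\]

\begin{lemma}[Properties of the Overlap Measure]\label{lem:nu}
The Brascamp--Lieb and Harg\'e inequalities hold for $\nu$ with $\Sigma=2A\oplus2A$. For $q\ge2$,
\begin{equation}\label{eq:mom}
\E\|Z\|_q^q\le C_q\alpha^{q/2}\vol\;,\qquad\E\|\br p^{1/4}Z\|_4^4\lesssim\alpha^2\vol\;,\qquad\E\|W\|_2^2\lesssim\alpha^3\vol\;.
\end{equation}
Let $U(Z,Z')\in\mathcal Z$ be smooth, and bounded by a power of $1/\alpha$ on the support of $\nu$. Then, up to $O(\alpha^{100})$,
\begin{align}
\E\br{U,Z-t\hZ'}&=\E\tr t\,\partial_ZU\;,\label{eq:ibp1}\\
\E\br{U,Z}&=\E\tr(\fp\,\partial_ZU+\fn\,\partial_{Z'}U)-\E\br{U,\fp W'+\fn W}\;,\label{eq:ibp2}\\
\E\br{U,Z-Z'}&=\E\tr\tA(\partial_Z-\partial_{Z'})U+\E\br{U,\tA(W-W')}\;.\label{eq:ibp3}
\end{align}
\end{lemma}

\begin{proof}
We work on the range of $t$. On the support of $\nu$, the derivatives of $W$ and $W'$ have norm $O(\alpha^{2/3})$. Leaving out the cutoffs, the Hessian of minus the logarithm of the Lebesgue density of $\nu$ is thus
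\[
\begin{pmatrix}t^{-1}&-1\\-1&t^{-1}\end{pmatrix}+O(\alpha^{2/3})\ \ge\ \frac12\,(A^{-1}\oplus A^{-1})\;,
\]
since $t^{-1}-1=A^{-1}\gtrsim\alpha^{1/3}$. This proves the first claim. For a Gaussian matrix with covariance $2A$, the matrices $\E XX^*$ and $\E X^*X$ are diagonal, with entries at most $\mu_i$. So \eqref{eq:mi} gives the first bound in \eqref{eq:mom}. The second follows in the same way: a weight $\br p^{1/2}$ in the definition of $\mu_i$ only changes $\br i^{-4}$ to $\br i^{-7/2}$. The third follows from $W=ZZ'^*ZG$ and H\"older's inequality.

Formula \eqref{eq:ibp1} is Gaussian integration by parts, except for a term containing $\nabla\chi$. This term is supported where $\|Z\|_\infty\ge\alpha^{1/3}$. The bounds \eqref{eq:mom} also hold if $\chi$ is replaced by the indicator function of its support. For that measure, Markov's inequality shows that $\|Z\|_\infty\ge\alpha^{1/3}$ has probability at most $C_q\alpha^{q/6}\vol$, for every $q$. Since $\vol$ is a power of $1/\alpha$, the term is negligible. The other two formulas are linear combinations of \eqref{eq:ibp1} and of its analogue with $Z$ and $Z'$ exchanged.
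\end{proof}

In particular, if $C$ is symmetric and $\|AC\|\lesssim\alpha$, then \eqref{eq:ibp2} and \eqref{eq:mom} give
\begin{equation}\label{eq:quad}
\E\br{Z,CZ}=\tr C\fp+O(\alpha^3\vol)\;,\qquad\E\br{Z',CZ}=\tr C\fn+O(\alpha^3\vol)\;.
\end{equation}
By \eqref{eq:norms} and \eqref{eq:M}, this applies to $M$, and to every symmetric kernel whose entries are bounded by a multiple of those of $\V^\x$. These operators have norm $O(\alpha)$. For them we may therefore also replace $Z,Z'$ by $\hZ,\hZ'$ in \eqref{eq:quad}.

\subsection{The energy}

The transition density matrix between $\Theta(Z')$ and $\Theta(Z)$ is $1_B+i(\hZ-\hZ'^*)+Y$. Let $\mathsf E_l$ be the shift of momenta by $-l$. We apply Wick's theorem for two Slater determinants to \eqref{eq:H}. Terms that are odd in $(Z,Z')$ have zero expectation. Since $|e_r|+\sigma_r\le\ve_r$, we get
\begin{equation}\label{eq:en}
\begin{split}
\br{H[v]}-E_\Omega[v]\le\E\Big[&\br{\hZ',\lambda Z}-\tfrac12\br{\hZ-\hZ',\V(\hZ-\hZ')}+\br{\hZ,\V^\x\hZ}+\br{\hZ',M\hZ}\\
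&+\tfrac12\sum_lv_l|\tr\mathsf E_lY|^2-\tfrac12\sum_lv_l\tr\mathsf E_lY\mathsf E_{-l}Y\Big]+C\alpha^3\vol\;.
\end{split}
\end{equation}
In the rest of this section, $\simeq$ means equality up to $O(\alpha^3\vol)$, and $|X|_\G^2=\br{X,\G X}$.

\paragraph{The kinetic term.}
The derivative $\mathcal J=\partial_Z\hZ'$ is the symmetric map $X\mapsto-\hZ'X^*\hZ'$. It satisfies $\tr\G\mathcal J=-\br{\hZ',\G^\x\hZ'}$. By \eqref{eq:ibp1} and \eqref{eq:ric2},
\[
2\,\E\br{\hZ',\lambda Z}\simeq\E|(1-t)\hZ'|_\G^2+\E\tr(1-t)\G(1-t)\mathcal J\;.
\]
With $U=\G(Z-(2-t)\hZ')$, formula \eqref{eq:ibp1} also gives
\[
\E|Z-\hZ'|_\G^2-\E|(1-t)\hZ'|_\G^2\simeq\tr t\G-\E\tr t\G(2-t)\mathcal J\;.
\]
We combine these identities and use \eqref{eq:ring}. Since $\|\G\|\,\E\|W\|_2^2\lesssim\alpha^3\vol$, we find
\begin{equation}\label{eq:kin}
\E\big[\br{\hZ',\lambda Z}-\tfrac12|\hZ-\hZ'|_\G^2\big]\simeq E_{\rm ring}-\tfrac12\E\br{\hZ,\G^\x\hZ}+\E\br{\G W,Z-Z'}\;.
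\end{equation}
In the last term we replace $W$ by $ZZ'^*Z$ and apply \eqref{eq:ibp3}. By \eqref{eq:mom}, both steps cost $O(\|\G\|\alpha^3\vol)$. The derivative that appears is
\[
X\mapsto XZ'^*Z+ZZ'^*X-ZX^*Z\;.
\]
The first two terms contribute $\E\br{Z',dZ}$. Here $d$ multiplies $Z(p,h)$ by $d_p+d_h$, with $0\le d_i\le\sum_kg_k\|\tA_k\one\|_\infty\lesssim\theta$. By \eqref{eq:quad} and \eqref{eq:norms}, this contribution is $O(\alpha^3\vol)$. The third term contributes $-\br{\tA\G,\fp}_\x$, again by \eqref{eq:quad}.

\paragraph{The quadratic exchange terms.}
By \eqref{eq:quad}, $\E\br{\hZ',M\hZ}\simeq\tr M\fn$. By \eqref{eq:quad} and \eqref{eq:ric2}, the crossed terms from \eqref{eq:en} and \eqref{eq:kin} add up to
\[
\br{\V,\fp}_\x-\tfrac12\br{\G,\fp}_\x-\br{\tA\G,\fp}_\x=\tfrac12\br{\Delta\fp,\fp}_\x+\br{\V-\G,\fp}_\x\;.
\]
By Lemma \ref{lem:ex}, the terms considered so far thus sum to $\cE+O(\alpha^3\vol)$.

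\paragraph{Small momenta.}
We still have the term $-\frac12\sum_k(v_k-g_k)\E|\one^T(\hZ-\hZ')_k|^2$. We drop the summands with $|k|>k_0$, which are non-positive. The variables $\one^TW_k$ and $\one^T\tA W_k$ are odd. By the Brascamp--Lieb inequality their second moments are $O(\alpha^{-1/3}\alpha^{4/3}|L_k|)$. Hence \eqref{eq:ibp3} gives
\[
\E|\one^T(\hZ-\hZ')_k|^2=2\,\one^T\tA_k\one+O(\alpha^{1/2}|L_k|)\;.
\]
For $|k|\le k_0$, \eqref{eq:ric} and the Cauchy--Schwarz inequality yield
\[
|L_k|-2\,\one^T\tA_k\one=\frac{\one^T\lambda y}{g_k}\le\Big(\frac{\one^T\lambda\one}{2g_k}\Big)^{1/2}\lesssim\frac{k_0^2}\kappa\,\vol\;.
\]
Since $\sum_{|k|\le k_0}v_k\lesssim\alpha k_0$ and $\alpha k_0^3/\kappa=\alpha^3$, the term is at most $-\cI+C\alpha^3\vol$.

\paragraph{The terms containing $Y$.}
The periodic Coulomb potential $V(x-y)$ is bounded in absolute value by $C/\operatorname{dist}(x,y)$. By Kato's inequality, $|V(x-y)|$ is bounded as a form by $C\br{p_x}$ and by $C\br{p_y}$. Hence it is also bounded by $C\br{p_x}^{1/2}\br{p_y}^{1/2}$. The last sum in \eqref{eq:en} is therefore at most $C\alpha\,\E\|\br p^{1/4}Y\br p^{1/4}\|_2^2\lesssim\alpha^3\vol$ in absolute value.

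For the other sum write $Y=Y_2+Y_4$, with $Y_2=ZZ'^*-Z'^*Z$ and $Y_4=Z(G-1)Z'^*-(G-1)Z'^*Z$. For $l\ne0$, both $\tr\mathsf E_lY_2$ and $\tr\mathsf E_lY_4$ have mean zero, by translation invariance. The first is the bilinear form in $(Z',Z)$ with matrices $J_{k,k+l}$. By the Brascamp--Lieb and Harg\'e inequalities,
\[
\E|\tr\mathsf E_lY_2|^2\lesssim\sum_k\tr A_kJ_{k,k+l}A_{k+l}J_{k,k+l}^T\;.
\]
So $Y_2$ contributes $O(\alpha^3\vol)$, by Lemma \ref{lem:ladder}(ii).

The gradient of $\tr\mathsf E_lY_4$ has norm at most $C(\|Z\|_6+\|Z'\|_6)^3$. Hence $\E|\tr\mathsf E_lY_4|^2\lesssim\alpha^{8/3}\vol$. For $|l|\ge6$ we gain a factor $|l|^{-1}$. Indeed, only $Z(G-1)Z'^*$ contributes, and we may insert $P_l=1_{|p|\ge|l|/2}$ next to one of its two outer factors. If the derivative falls on that factor, we use $\|AP_l\|\lesssim|l|^{-4}$. Otherwise we use $\E\|P_lZ\|_6^6\lesssim(\alpha/|l|)^3\vol$, which is proved like \eqref{eq:mom}. Only $|l|\le2k_\infty+2$ occurs, so $Y_4$ contributes $O(\alpha^{11/3}\lo\vol)$. This proves the energy bound.

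Finally, the expansion leading to \eqref{eq:en} gives
\[
\br{\rho_k^*\rho_k}\lesssim|B|+\E|\tr\mathsf E_kY|^2+\E\|Z\|_2^2\lesssim\vol\;.
\]
Here we used the Brascamp--Lieb inequality in the form $\E|\tr\mathsf E_kY|^2\lesssim\|A\|\,\E\|Z\|_2^2$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

By Proposition \ref{prop:asym}, it only remains to pass from the torus to the cube.

\paragraph{Lower bound.}
Make the choice (L). We write $\alpha/|x|=U_1+U_2+U_3$, where $U_1=\alpha e^{-k_\infty|x|}/|x|$ and $\widehat U_3(k)=\vol g_k$. Then $\widehat U_2(k)=\vol(\varphi v_k-g_k)$ is non-negative and supported in $|k|\le k_0$. Since $U_1\ge0$, the part of the potential energy due to $U_1$ is at least $-C\alpha k_\infty^{-2}N$. The functions $U_2$ and $U_3$ are bounded and of positive type. Their parts are thus at least $-NU_2(0)/2$ and $-NU_3(0)/2$. In particular, the kinetic energy of the ground state is $O(N)$ at fixed $\alpha$.

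If $\mathcal C$ has side $L_0$, we regard it as a subset of the torus of side $L=L_0+\sqrt{L_0}$. The potential $U_3$ decays faster than any power, so periodizing it costs $o(\vol)$. The norm of $U_3*1_{\mathcal C}-\widehat U_3(0)$ in $L^{5/2}(\mathcal C)$ is $o(\vol^{2/5})$. By the Lieb--Thirring inequality, the electron density has $L^{5/3}$ norm $O(\vol^{3/5})$. Hence the background terms of $U_3$ cancel its zero mode, up to $o(\vol)$. The ground state energy is therefore at least
\[
\inf\operatorname{spec}H[g]-\tfrac12NU_2(0)-C\alpha^3\vol-o(\vol)\;.
\]
Since $|L_k|\le|B|$ and $\varphi\le1$, we have $E_\Omega[g]-\frac12NU_2(0)\ge E_\Omega[v]-\cI-o(\vol)$. Theorem \ref{thm:low} now gives the lower bound.

\paragraph{Upper bound.}
We use a standard window construction; see \cite{Ro}. Let $\Psi$ be the normalized state of Theorem \ref{thm:up}, and let $n=|B|/L^3$. Set $\delta=L^{-1/2}$. Choose a real function $u$ with $\sum_{z\in L\mathbb Z^3}u(\cdot+z)^2=1$ and $|\nabla u|\lesssim\delta^{-1}$, supported in a cube of side $L'=L+2\delta$. Then $\prod_ju(x_j)\Psi$ is normalized and has density $nu^2$. Its kinetic energy exceeds that of $\Psi$ by $O(L^2/\delta)$. We tile a large cube with cells of side $L'$, put one copy in each cell, and take the background density $n'=|B|/L'^3$.

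Let $\mu=L^{-1/10}$, and split $1/|x|=Y_\mu+U_\mu$ with $Y_\mu=e^{-\mu|x|}/|x|$. Per cell, the potential energy is at most $\alpha$ times the sum of the following three terms.
\begin{itemize}
\item[(a)] The Coulomb energy of the mean charge density. Each cell is neutral. By the Poincar\'e--Sobolev inequality, this term is at most $C\|nu^2-n'\|^2_{L^{6/5}(\text{cell})}\lesssim L^{5/2}$.
\item[(b)] The $Y_\mu$-interaction within a cell, minus the $Y_\mu$-self-energy of $nu^2$. The interaction is at most that of the periodization of $Y_\mu$ in the state $\Psi$. The self-energy cancels the zero mode, up to $O(L^2\mu^{-3})$. By positivity of the Fourier coefficients of $U_\mu$, the other modes give at most the periodic Coulomb energy of $\Psi$ plus $C\mu L^3$.
\item[(c)] The $U_\mu$-energy of the density fluctuations within a cell. Each Fourier component of the density has the form $\sum_jF(x_j)$, with $F$ periodic and $|F|\le1$. Its variance is at most $\sup_{k\ne0}\br{\rho_k^*\rho_k}\lesssim L^3$. Since $U_\mu(0)=\mu$, this term is $O(\mu L^3)$.
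\end{itemize}
So the energy per unit volume is at most $\br{H[v]}/L^3+CL^{-1/10}$. A dilation by a factor $1+O(1/L)$ changes $n'$ into $n_0$, at a cost $O(k_\infty^2/L)$. For $n_*$ large, all these errors are $O(\alpha^3)$. Theorem \ref{thm:up} gives the upper bound, and Theorem \ref{thm:main} is proved. \qed

\appendix

\section{Bounds on exchange and ladder sums}\label{app:sums}

\begin{lemma}[Second-Order Exchange]\label{lem:ex}
We have $\one^TA_k^\x\one\lesssim\alpha\bar k\br k^{-4}\vol$. Up to errors $O(\alpha^3\vol)$,
\begin{gather*}
\tfrac12\br{\G,A^{(1)}}_\x=c_\x\alpha^2\vol\;,\qquad\br{\V-\G,\fp}_\x=0\;,\\
\tfrac12\br{\Delta\tA,A}_\x=\tfrac12\br{\Delta\fp,\fp}_\x=\tfrac12\br{\G,A^{(1)}}_\x+\br{\V,\fp-A^{(1)}}_\x\;.
\end{gather*}
\end{lemma}

\begin{proof}
We parametrize $(ph;p'h')$ by $k=p-h$, $k'=p-h'$ and $h$. The four numbers $|e_r|$ add up to $\Delta_0=2k\cdot k'$, and $h$ ranges over a set of volume $\omega(k,k')$. Let $K=\max\{|k|,|k'|\}$. By \eqref{eq:bip}, $\omega\lesssim\Delta_0^2/K$. Hence
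\[
\omega/\Delta_0\lesssim\min\{|k|,|k'|\}\;,\qquad\omega/\Delta_0^2\lesssim1/K\;.
\]
Also $|k-k'|\le2$, and $\omega/\Delta_0\lesssim K^{-2}$ for large $K$. This gives the first claim.

The operation $\Delta$ multiplies a kernel by $\Delta_0+O(\alpha(1+\Delta_0))$. Replacing this factor by $\Delta_0$ in $\br{\G,A^{(1)}}_\x$ therefore costs $O(\alpha^3\vol)$. Replacing one factor $g$ by $v$ costs $O(\alpha^2(k_0^2+k_\infty^{-2})\vol)$. This proves the next two claims.

For the last claim we expand both kernels around $A^{(1)}$. We use $\Delta A^{(1)}=\G$ and $A+\tA=2\fp$, and the fact that $\Delta$ commutes with crossing. By \eqref{eq:ptw}, the quadratic remainder is at most
\[
C\alpha^2\vol\int\frac{\zeta_k\zeta_{k'}\min\{|k|,|k'|\}}{|k|^2|k'|^2}\,dk\,dk'\lesssim\alpha^2\kappa^3\vol\;.\qedhere
\]
\end{proof}

\begin{lemma}[Single-Loop Sums]\label{lem:loop}
We have $\sum_kg_k\|A_k^\x\one\|^2\lesssim\alpha^3\vol$. The same bound holds for
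\[
\sum_l\ \sum_{ph;p'h'}g_l\,A^\x(ph;p'h')\,A(\tilde p\tilde h;\tilde p'\tilde h')\;,
\]
where the arguments of $A$ arise from $p,h,p',h'$ by shifting two given legs by $\pm l$, in a way that conserves momentum.
\end{lemma}

\begin{proof}
By \eqref{eq:ptw}, $A(ph;p'h')\le(\tau_{ph}\tau_{p'h'})^{1/2}$. Each summand is thus at most $g\,(\tau_1\tau_2+\tau_3\tau_4)$, for any grouping of the four factors into two couples. Four momenta are summed.

Suppose that the two factors of a couple share a leg. Once their three momenta are fixed, the remaining free momentum is a hole. So the argument of $g$ ranges over a ball of radius one, and the sum is at most $C\alpha\sum_i\mu_i^2$. Suppose instead that the two factors contain holes differing by $\pm l$. Then the sum is at most $\sum_{i}\sum_{|l|\le2}g_l\mu_i\mu_{i+l}\lesssim\alpha\sum_i\mu_i^2$. In both cases \eqref{eq:mi} gives $O(\alpha^3\vol)$.

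In the first sum of the lemma, the factors are $\tau_{ph'}\tau_{ph''}$ and $\tau_{p'h}\tau_{p''h}$, so both couples share a leg. The same can be arranged in the second sum if two particles or two holes are shifted. If a particle and a hole are shifted, we couple the two factors containing that hole before and after the shift. The other two factors then share the other hole.
\end{proof}

\begin{lemma}[Ladder Sums]\label{lem:ladder}
Let $K=\max\{|k|,|k'|\}$.
\begin{itemize}
\item[(i)] We have $\sum_{k,k'}v_{k-k'}b_kb_{k'}\,\xi(k,k')\lesssim\alpha^3\vol$ if $\xi$ is $(1+|k|/\kappa)^{-1}$, or $(1+|k-k'|/\kappa)^{-1}$, or the indicator function of $\alpha|k-k'|\le C\ell(K\br K)$.
\item[(ii)] We have $\sum_{k,k'}v_{k-k'}\tr A_kJ_{kk'}A_{k'}J_{kk'}^T\lesssim\alpha^3\vol$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The regions $K\le\kappa$ and $K\ge1$ contribute $O(\alpha^3\vol)$ even for $\xi=1$. In between, the sum is bounded by $C\alpha^3\vol$ times the integral of $\xi$ against the dilation invariant measure $(|k||k'||k-k'|)^{-2}dk\,dk'$. A dyadic shell in $K$ has measure $O(1)$. The part of it where $|k|$, $|k'|$ or $|k-k'|$ is at most $\delta K$ has measure $O(\delta)$. So the shell contributes $O(\sqrt{\kappa/K}+K)$, which is summable over the shells.

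(ii) By \eqref{eq:int}, $0\le A\le A^{(1)}$ also as operators. The trace is therefore at most $g_kg_{k'}\|j\|^2_{L^2(\mathbb R_+^2)}$, where
\[
j(s,s')=\big(e^{-s\lambda_k}\one\big)^TJ_{kk'}\,e^{-s'\lambda_{k'}}\one\;.
\]
The function $e^{-s\lambda-s'\lambda'}$ has norm $\frac12(\lambda\lambda')^{-1/2}$. A relative change of size $\delta$ in $\lambda,\lambda'$ changes it by $O(\delta)$ times this norm. In particular $\|j\|\lesssim\vol/(\br k\br{k'})$, which suffices for $K\ge1/100$. For smaller $K$ we claim that
\begin{equation}\label{eq:j}
\|j\|\lesssim\vol\Big(K^{1/4}+\alpha\lo+\big(\theta/\min\{|k|,|k'|\}\big)^{1/4}\Big)\;.
\end{equation}
Since $g_k\lesssim\alpha\vol^{-1}(|k|+k_0)^{-2}$, this implies (ii), by the argument used for (i).

By \eqref{eq:bip}, the last two terms in \eqref{eq:j} account for replacing $\ve$ by $|e|$. Now $j$ is the difference of two integrals. One runs over holes $h=(1-x)\mathbf n$ such that $h+k$ and $h+k'$ are particles. The other runs over particles $p=(1+x)\mathbf n$ such that $p-k$ and $p-k'$ are holes. Here $|\mathbf n|=1$. In both integrals $x\le\min\{|k|,|k'|\}$ and $\lambda_k=2k\cdot\mathbf n+O(|k|K)$, and similarly for $k'$. By the Cauchy--Schwarz inequality and \eqref{eq:bip}, the directions with $k\cdot\mathbf n\le K^{1/2}|k|$ or $k'\cdot\mathbf n\le K^{1/2}|k'|$ contribute $O(K^{1/4})$. For the other directions, both integrals run over $0<x<\min\{k\cdot\mathbf n,k'\cdot\mathbf n\}$, with energies $2k\cdot\mathbf n$ and $2k'\cdot\mathbf n$, up to relative errors $O(K^{1/2})$. The main terms cancel, and \eqref{eq:j} follows.
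\end{proof}

\section{Proof of Proposition \ref{prop:asym}}\label{app:asym}

We pass to integrals and normalize per unit volume. Thus $\sum_k$ stands for $(2\pi)^{-3}\int dk$, and $v_k=4\pi\alpha/|k|^2$. The second term of $\cE$ gives $c_\x\alpha^2$, by Lemma \ref{lem:ex}. A superscript $0$ refers to the choice $\ve=|e|$, $g=v$. With $q^2=2\alpha/\pi$, the Lindhard formula reads $v_k\Pi^0_k(2|k|u)=q^2Q(|k|,u)/|k|^2$. The integrals below are those of \cite{GB,CM}; we include the error estimates.

\subsection{The ring term}

Write $Q=\Phi(k/2)/2k$. Two integrations by parts in \eqref{eq:Lind} give
\[
\Phi''(z)=\frac{2(z+1)}{(z+1)^2+u^2}+\frac{2(z-1)}{(z-1)^2+u^2}-\log\frac{(z+1)^2+u^2}{(z-1)^2+u^2}\;.
\]
The function $\Phi$ is odd and $\Phi'(0)=4R$. So, for $k\le1$,
\begin{equation}\label{eq:Qexp}
Q=R+k^2R_2+O\Big(\frac{k^4}{1+u^2}\Big)\;,\qquad R_2(u)=-\frac1{12(1+u^2)^2}\;.
\end{equation}
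For all $k$ we have $Q\lesssim(1+k^2+u^2)^{-1}$. Now
\[
E^0_{\rm ring}=-\frac1{2\pi^3}\int_0^\infty du\int_0^\infty k^3f(q^2Q/k^2)\,dk\;.
\]
Write $f(x)=x^2/2-f_3(x)$, so that $f_3'=x^2/(1+x)$ and $0\le f_3''\le2x$. For $k\ge1$, the function $f_3$ contributes $O(\alpha^3)$. For $k\le1$, by \eqref{eq:Qexp},
\[
f_3(q^2Q/k^2)=f_3(q^2R/k^2)+q^2R_2\,f_3'(q^2R/k^2)+O\big(q^6k^{-2}(1+u^2)^{-2}\big)\;.
\]
With $z=q^2R$ we have
\[
\int_0^1k^3f\Big(\frac z{k^2}\Big)dk=\frac{z^2}4\Big(\frac12-\log z\Big)+O(z^3)\;,\qquad\int_0^1k^3f_3'\Big(\frac z{k^2}\Big)dk=\frac{z^2}2\log\Big(1+\frac1z\Big)\;.
\]
The substitution $u=\cot\phi$ gives $\int_0^\infty R^2=\frac\pi3(1-\log2)$ and $\int_0^\infty R^2(1+u^2)^{-2}=\frac\pi{48}(\pi^2-6)$. Therefore
\begin{equation}\label{eq:ring0}
E^0_{\rm ring}=c_1\alpha^2\log\alpha+(c_2-c_\x)\alpha^2+\frac{\pi^2-6}{288\pi^5}\,\alpha^3\log\alpha+O(\alpha^3)\;.
\end{equation}

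Next, let $E'_{\rm ring}$ be the ring energy with $\ve=|e|$ and with the interaction $g$. The momenta $|k|>k_0$ contribute $O(\alpha^2/k_\infty)$ to $E'_{\rm ring}-\cI-E^0_{\rm ring}$. Since $\int_0^\infty\Pi^0_k\,ds=\pi|L_k|$, the other momenta contribute
\[
\frac1{2\pi}\sum_{|k|\le k_0}\int_0^\infty\log\frac{1+g_k\Pi_k^0}{1+v_k\Pi_k^0}\,ds\;.
\]
This is $O(\kappa k_0^3)=O(\alpha^3)$, because $v_k\Pi_k^0(s)\lesssim\alpha/s^2$. So \eqref{eq:ring0} also holds for $E'_{\rm ring}-\cI$.

\subsection{The exchange correction to the polarization}

It remains to evaluate
\[
X=E_{\rm ring}-E'_{\rm ring}+\tr M\fn+\br{\V,\fp-A^{(1)}}_\x\;.
\]
Let $\phi_s(p)=(\lambda_p+is)^{-1}$ and $z_k(s)=g_k\Pi_k/(1+g_k\Pi_k)\lesssim\zeta_k$. By \eqref{eq:int},
\[
\fn=\frac g\pi\int_0^\infty z\,\Re\phi_s\phi_s^T\,ds\;,\qquad\fp-A^{(1)}=-\frac g\pi\int_0^\infty z\,\Re\phi_s\overline{\phi_s}{}^{\,T}ds\;.
\]
By \eqref{eq:ring}, the derivative of $E_{\rm ring}$ with respect to $\lambda_p$ is $\fn(p,p)$. We interpolate linearly between $|e|$ and $\ve$. The bounds \eqref{eq:norms} hold along the interpolation, so the part $\ve-|e|-\sigma$ contributes $O(\alpha^3)$, by \eqref{eq:eps}. Thus $X$ is, up to $O(\alpha^3)$, a sum of three terms of the form
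\[
\frac1\pi\sum_kg_k\int_0^\infty z_k\,\Re\big(\phi_s^TC_k\phi_s^\sharp\big)\,ds\;.
\]
Here $\phi^\sharp$ is $\phi$ or $\overline\phi$, and $C_k$ is $\operatorname{diag}(\sigma_p+\sigma_{p-k})$, $M_k$ or $-\V_k^\x$. The first of these terms is averaged over the interpolation. In each case $\|C_k\|\lesssim\alpha\bar k\log(2/\bar k)$, and $\int\|\phi_s\|^2ds\lesssim\br k^{-2}$. So the regions $|k|\ge1$ and $|k|\le\alpha^{2/3}$ contribute $O(\alpha^3)$.

In the remaining region, the relative difference between $\lambda_p$ and $\lambda_p^0$ changes $\phi_s(p)$ by at most $C\alpha^{1/6}(|k|/\lambda^0_p)^{1/4}|\phi^0_s(p)|$. By \eqref{eq:bip}, it follows that $|z_k-z_k^0|\lesssim\min\{1,\alpha^{7/6}/|k|^2\}$. Replacing $\phi$, $z$ and $g$ by $\phi^0$, $z^0$ and $v$ therefore costs $O(\alpha^{19/6}\lo^2)$.

We now combine the three terms. Let $\varsigma(p)=1_B(p-k)-1_B(p)$, which equals $\pm1$ on $L_k^\pm$, and let $\psi(p)=(|p|^2-|p-k|^2+is)^{-1}$. For $p\in L_k$ we have $\psi(p)=\phi_s^0(p)$ and $\psi(k-p)=-\overline{\phi_s^0(p)}$. Also $\sigma_p+\sigma_{p-k}=\sum_{p'}\varsigma(p')v_{p-p'}$, where here and below $p$ and $p'$ have equal spins. Hence
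\begin{equation}\label{eq:X}
\begin{gathered}
X=\frac1\pi\sum_{\alpha^{2/3}\le|k|\le1}v_k\int_0^\infty z_k^0(s)\,\Pi^{(1)}_k(s)\,ds+O(\alpha^3)\;,\\
\Pi_k^{(1)}(s)=\frac14\Re\sum_{p,p'}\varsigma(p)\varsigma(p')\,v_{p-p'}\big(\psi(p)-\psi(p')\big)^2\;.
\end{gathered}
\end{equation}
This is the familiar form of the first-order polarization; see \cite{HAS}. The square removes the singularity of $v$.

To find the limit of small $k$, put $P=p-k/2$. Differentiating $1_B(P-\tau k)$ in $\tau$, we see that $\varsigma(p)\,dp$ is the image of $(k\cdot\mathbf n)\,d\mathbf n\,d\tau$ under $P=\mathbf n+\tau k$, where $\mathbf n\in S^2$ and $|\tau|\le1/2$. With $c=k\cdot\mathbf n/|k|$ and $x=c+\tau|k|$, we get
\[
\Pi_k^{(1)}(2|k|u)=\frac\alpha{128\pi^5}\Re\int\frac{(x-x')^2}{|P-P'|^2}\,\frac{cc'\;d\mathbf n\,d\mathbf n'\,d\tau\,d\tau'}{(x+iu)^2(x'+iu)^2}\;.
\]
The first fraction is at most one. It differs from its value at $k=0$ by at most $C|k|/|\mathbf n-\mathbf n'|$. The integral of $|\mathbf n-\mathbf n'|^{-2}$ over the two azimuths is $2\pi^2/|c-c'|$. Therefore
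\begin{equation}\label{eq:P1}
\begin{gathered}
\Pi_k^{(1)}(2|k|u)=\frac\alpha{64\pi^3}R_1(u)+O\big(\alpha|k|(u^{-4}+u^{-5})\big)\;,\\
R_1(u)=\Re\int_{[-1,1]^2}\frac{cc'\,|c-c'|\,dc\,dc'}{(c+iu)^2(c'+iu)^2}=-8\Big(3R-\frac{1+R}{1+u^2}\Big)\;.
\end{gathered}
\end{equation}
For the last equality, write the integral as $2\int_{-1}^1(P_u(c)-P_u(-1))(P_u(1)-P_u(c))\,dc$, with $P_u(c)=\log(c+iu)+iu/(c+iu)$. All the resulting integrals are elementary.

We use \eqref{eq:P1} for $u\ge|k|^{1/8}$. For smaller $u$ we use the boundedness of $R_1$ and the bound on $\|C_k\|$. We also use $\int_0^{2|k|^{9/8}}\|\phi^0_s\|^2ds\lesssim|k|^{1/16}$, which follows from \eqref{eq:bip}. This yields
\[
\int_0^\infty\Big|\Pi_k^{(1)}(2|k|u)-\frac\alpha{64\pi^3}R_1(u)\Big|\,du\lesssim\alpha|k|^{1/20}\;.
\]
So replacing $\Pi^{(1)}$ by its limit in \eqref{eq:X} costs $O(\alpha^3)$. After this replacement, the region $|k|\le\kappa$ contributes $O(\alpha^3)$. For $|k|\ge\kappa$ we have $z_k^0=q^2R/|k|^2+O(\alpha+\alpha^2|k|^{-4})$, by \eqref{eq:Qexp}. We conclude that
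\[
X=\frac{\alpha^3}{8\pi^6}\,\log\frac1\kappa\int_0^\infty RR_1\,du+O(\alpha^3)\;.
\]
The substitution $u=\cot\phi$ gives $\int_0^\infty R/(1+u^2)=\frac\pi2(1-\log2)$ and $\int_0^\infty R^2/(1+u^2)=\frac\pi2-\frac{\pi^3}{24}$. Hence $\int_0^\infty RR_1=-\frac\pi3(\pi^2-12\log2)$, and
\[
X=\frac{\pi^2-12\log2}{48\pi^5}\,\alpha^3\log\alpha+O(\alpha^3)\;.
\]
Together with \eqref{eq:ring0} and Lemma \ref{lem:ex}, this proves Proposition \ref{prop:asym}. \qed

\end{document}
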